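# Exact critical exponents of interacting aperiodic quantum chains from a convergent strong-disorder renormalization group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the strong-disorder renormalization group gives the exact critical exponents of a family of quantum spin chains with no free-fermion solution. The models are $q$-state quantum Potts chains, with $q$ a prime power, perturbed by weak symmetric finite-range interactions of either sign. Their bonds follow the substitution $a\to ab^k$, $b\to a$, with $k\ge3$. At a large but fixed coupling ratio we construct the critical point, and we bound the gap and the bulk magnetization from both sides, uniformly in the length and in the distance to criticality. The tunneling, correlation-length and magnetization exponents depend neither on $q$ nor on the interaction. They are the ones predicted for the Ising chain by Oliveira Filho, Faria and Vieira.

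## 1. Introduction

A spatial modulation of the couplings can change the nature of a quantum phase transition. In the random quantum Ising chain it leads to activated scaling, as Fisher showed with the strong-disorder renormalization group (SDRG) of Ma, Dasgupta and Hu [1,2]. Deterministic modulations act similarly when their wandering exponent $\omega$ is positive, in agreement with the Harris-Luck criterion [3–5].

Oliveira Filho, Faria and Vieira [6] applied the SDRG to Ising chains whose bonds $J_a,J_b$ follow the rule $a\to ab^k$, $b\to a$. The substitution matrix has eigenvalues $\lambda$ and $-\zeta$, where
$$\lambda=\tfrac12\left(1+\sqrt{1+4k}\right),\qquad \zeta=\lambda-1,\qquad \lambda\zeta=k .$$
For $k\ge3$ they predicted a critical gap $\exp(-cL^{\omega})$, a correlation-length exponent $\nu$ and a magnetization exponent $\beta$, with
$$\omega=\frac{\ln\zeta}{\ln\lambda},\qquad \nu=\frac1{1-\omega},\qquad \beta=\nu\left[1-\frac{\ln(k+1)}{2\ln\lambda}\right].\tag{1}$$
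Their decimation rule keeps only the leading order of perturbation theory.

Exact results for such chains [3–5,7] rely on free fermions. The SDRG suggests that integrability plays no role. Senthil and Majumdar argued that random Potts chains have $q$-independent exponents [8], and similar calculations exist for aperiodic and quasiperiodic Potts chains [9,10] and for the contact process on the present sequences [11]. None of these controls the neglected terms. The rigorous RG of Gallone and Mastropietro [12] treats the opposite situation, a weak irrelevant modulation of the Ising model. We know of no proof of (1) for an interacting chain.

In this paper we give one. The main obstacle is that the RG flow has an unstable direction, which amplifies any error made at an early step. We therefore make each step exact. The chain is written as a gas of events in imaginary time, in which every event carries the small rate of its own coupling. Decimation preserves this structure, and the multi-event terms contract. The tools are cluster expansions [13,14], used in space-time as in [15] and iterated over scales as in [16]. The decimation pattern is that of [6], and the $q$-dependent factor in the decimation rule is that of [8].

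Section 2 defines the chains and states the theorem. Section 3 constructs the exact RG step, and Section 4 follows its flow. Section 5 derives the gap and the magnetization. The last section discusses the scope of the result.

## 2. Aperiodic Potts chains and their block hierarchy

Let the spins $s_x$ take values in the field $\mathbb F_q$, and let $\chi$ be a nontrivial additive character. We number sites and bonds alternately by an integer $i$, and call both *generators*. For a site, $X_i(a)$ shifts its spin by the *charge* $a$. For a bond, $X_i(a)=\chi(a(s_{x+1}-s_x))$. Then
$$X_i(a)X_i(c)=X_i(a+c),\qquad X_i(a)X_{i+1}(c)=\chi(ac)\,X_{i+1}(c)X_i(a),\tag{2}$$
and all other pairs commute. The Hamiltonian is
$$H=-\sum_i t_i\sum_{a\ne0}X_i(a)+V,\tag{3}$$
with $t_i=h$ on sites and $t_i\in\{J_a,J_b\}$ on bonds. For $V=0$ this is the quantum Potts chain. For $q=2$ and $V=0$ it is the chain of [6], up to normalization.

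The interaction $V$ is a Hermitian, $h$-independent combination of monomials in the $X_i(a)$, subject to three conditions.

- Each monomial spans at most $R_0$ generators, and its coefficient is at most $v_0J_b$ in modulus.
- The coefficient depends only on the charges and on the kinds of generator ($h$, $J_a$ or $J_b$) in the interval spanned.
- $V$ is real in the spin basis, and invariant under $s\to cs$ for all $c\ne0$.

This includes every weak, real, translation-invariant finite-range interaction with the permutation symmetry of the Potts model. For $q=2$, examples are second-neighbor bonds and transverse couplings of either sign.

Let $W_0$ denote a bond $J_b$, $W_1$ a site, and $W_2$ a bond $J_a$. Define the *blocks*
$$W_{n+3}=(W_{n+1}W_n)^k\,W_{n+1}.\tag{4}$$
Even blocks begin and end with bonds, and odd blocks with sites. Their lengths satisfy $|W_n|\asymp\lambda^n$, where $\asymp$ means that the ratio lies between two positive constants.

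The aperiodic chain results from the coding $a\mapsto W_{n+1}W_{n+2}$, $b\mapsto W_{n+1}W_n$ with $n=0$. By (4), any other $n$ gives the same chain apart from an initial piece. Thus, at *level* $n$, the block $W_{n+1}$ alternates with $W_n$ or $W_{n+2}$. The $W_n$ occur only inside copies of $W_{n+3}$, whose neighbors are copies of $W_{n+2}$.

As finite systems we take the segments
$$\mathcal C_N=W_NW_{N+1}W_N,$$
of length $L\asymp\lambda^N$, keeping those terms of $V$ that fit. For odd $N$ the ends are free. For even $N$ the leftmost spin is fixed at $0$, and the rightmost spin carries no field. Number the generators from 1. In both cases there is a basis labeled by variables $n_i\in\mathbb F_q$, $i$ odd, in which
$$X_i(a)\ \text{shifts}\ n_i\ \text{by}\ a\quad(i\text{ odd}),\qquad X_i(a)=\chi(a(n_{i+1}-n_{i-1}))\quad(i\text{ even}).\tag{5}$$
For odd $N$ this is the spin basis. For even $N$ it is the Fourier basis of the spin differences. Every nontrivial monomial has trace zero.

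**Theorem.** *Fix a prime power $q$, an integer $k\ge3$ and a range $R_0$. Let $\Gamma=\ln(J_b/J_a)$ be sufficiently large, and then let $v_0$ be sufficiently small. There is a critical field $h_c\in(J_a,J_b)$ with the following properties. Put*
$$\delta=\ln(h_c/h),\qquad \xi=|\delta|^{-\nu},$$
*with $\xi=\infty$ at $\delta=0$. Let $|\delta|$ be small, $N$ large, and $(-1)^N\delta\ge0$.*

*(i) The chain $\mathcal C_N$ has a unique ground state, and its gap $\Delta$ satisfies*
$$-\ln(\Delta/J_b)\asymp\min(L,\xi)^{\omega}.$$

*(ii) For even $N$, the ground-state magnetization satisfies*
$$\mathcal M=\frac1L\sum_y\langle\chi(s_y)\rangle\asymp\min(L,\xi)^{-\beta/\nu}.$$

*The exponents are given by (1), and the implied constants do not depend on $L$ or $\delta$.*

The sign condition selects the natural boundary condition on each side: fixed in the ferromagnetic phase and free in the paramagnetic phase. Below, $C$ and $c$ are positive constants that depend only on $q$ and $k$. Constants implied by $\asymp$ may also depend on $\Gamma$.

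## 3. An exact version of the strong-disorder RG step

### 3.1 A gas of retarded events

Imaginary time runs over a circle of length $\Theta$, the inverse temperature. An *event* $(i,a,\tau)$, with $a\neq0$, stands for $X_i(a)$ acting at time $\tau$. A *packet* $\gamma$ is a time-ordered list of $|\gamma|\ge1$ events, in which ties are also ordered. It carries two labels: an integer interval $I$ containing its generators, and an arc $A$ containing its times.

A *gas* $(r,\mu)$ is a complex measure on packets, invariant under time translation, with two parts. The first consists of single events, with density $r_i$ for each $a\ne0$ and with minimal labels. The second is a remainder $\mu$. Its partition function is
$$Z(r,\mu)=\sum_{m\ge0}\frac1{m!}\int \operatorname{tr}\,\mathrm T(\gamma_1\cdots\gamma_m)\,d\gamma_1\cdots d\gamma_m ,$$
where $\mathrm T$ orders all events in time and $\operatorname{tr}$ is the normalized trace. By the Dyson series, $\operatorname{tr}e^{-\Theta H}=Z(t,\mu)$, where $\mu$ consists of the monomials of $-V$.

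We write $\int^\circ$ for an integral per unit time, and call its value an *intensity*. Intensities also make sense when time runs over the whole line. Given positive *nominal rates* $t_i\le\rho$, we set
$$\|\mu\|=\frac1\rho\,\sup_i\int^\circ_{i\in I} e^{|I|+\rho|A|/4}\prod_{e\in\gamma}\frac{K\rho}{t_{i(e)}}\;d|\mu|(\gamma),\tag{6}$$
where $K$ is the constant in Lemma 1 below. A bound on this norm says that each event costs its own rate, however small that rate is.

### 3.2 Elimination of gapped cells

Consider disjoint, non-adjacent intervals $B$ of at most $2k+1$ generators, called *cells*. An event *touches* $B$ if its generator lies in $B$ or next to it. We assume the following.

- Each cell carries a space of dimension at most $q^{k+1}$.
- Each $X_i(a)$ is a tensor product of unitaries on the cells it touches and of a *slow* operator, possibly trivial. The trace factorizes accordingly.
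- Some single events have been resummed into cell Hamiltonians $H_B$. After subtraction of a constant, $H_BP=PH_B=0$ and $\|Qe^{-\tau H_B}\|\le e^{-\Omega\tau}$, where $P=|0\rangle\langle0|$ and $Q=1-P$.

Let $\bar\mu$ be the measure of all the other packets.

On each cell, insert $P+Q$ between consecutive events touching it. An *excursion* is a maximal sequence of events joined by $Q$ intervals. It may be a single event, or it may wind around the whole circle, with or without events. The trace on the cell is a product over excursions. A non-winding excursion contributes $\langle0|O\,Qe^{-\tau H_B}O'\cdots|0\rangle$, and a winding one contributes the corresponding trace.

A *polymer* is a connected set of packets and excursions, where a packet is linked to the excursions containing its events. Two polymers are *incompatible* if, on some cell, an event of one falls within an excursion of the other, or both have winding excursions. The partition function is a sum over compatible polymers of the product of their weights $w$, times the trace of their slow operators.

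Write each compatibility condition as $1-\mathbf 1(\text{incompatible})$, expand, and collect the connected graphs into *clusters*. The slow trace has modulus at most one and does not depend on the graph. If the cluster sum converges absolutely, the clusters therefore form a new gas of independent packets. Those with no slow operator exponentiate to a scalar.

We label polymers and clusters on the chain in which each cell is collapsed to one point. The interval $I$ is the union of the packet intervals, each collapsed and then enlarged by one on both sides, and of the cells of the excursions. The arc $A$ is the union of the packet arcs and the excursions. The weight of a cluster then depends only on data lying over $I$.

**Lemma 1.** *There are constants $K$ and $\kappa_0$ with the following property. Suppose that*
$$\sup_i\int^\circ_{i\in I}K^{|\gamma|}e^{|I|+\Omega|A|/4}\,d|\bar\mu|\le\kappa\Omega,\qquad \kappa':=\kappa+e^{-\Omega\Theta/4}\le\kappa_0 .\tag{7}$$
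*Then, for each $j$, the clusters with $j\in I$, taken in absolute value and weighted by $e^{|I|+\Omega|A|/4}$, have intensity at most $C\kappa'\Omega$. The same holds on the line, with $\kappa'=\kappa$.*

*Proof.* Let a polymer $p$ have $|p|$ events and total excursion length $\ell(p)$, and put $a(p)=|p|+\Omega\ell(p)/8$. Its excursions contribute at most $C^{|p|+1}e^{-\Omega\ell(p)}$. If it contains packets, then
$$|I(p)|\le\sum_\gamma(|I(\gamma)|+2),\qquad |A(p)|\le\sum_\gamma|A(\gamma)|+\ell(p).$$
Hence a factor $e^{-\Omega\ell(p)/2}$ remains after multiplication by $e^{2a(p)+|I(p)|+\Omega|A(p)|/4}$.

A set of packets admits at most $4^{|p|}$ choices of $P$ and $Q$. Each choice that forms a polymer contains a spanning tree whose edges are distinct $Q$ intervals. The polymer sum is thus bounded by a sum over trees, with vertex measure and edge factor
$$dm=C^{|\gamma|}e^{|I|+\Omega|A|/4}d|\bar\mu|,\qquad \mathcal K(\gamma,\gamma')=\sum_{e\in\gamma,\,e'\in\gamma'}e^{-\Omega\,\mathrm{dist}(\tau_e,\tau_{e'})/2}.$$
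Here $e$ and $e'$ must touch a common cell. For large $K$, (7) gives
$$\int\mathcal K(\gamma,\gamma')e^{|\gamma'|}dm(\gamma')\le C\kappa|\gamma|\le|\gamma|.$$
The sums over trees of depth at most $d$ rooted at $\gamma$ obey $\mathcal F_{d+1}\le\exp\int\mathcal K\mathcal F_d\,dm$. By induction, $\mathcal F_d(\gamma)\le e^{|\gamma|}$. Root the tree at a packet whose enlarged interval contains $j$, and add the event-free winding polymers. This gives
$$\sup_j\int^\circ_{j\in I}e^{2a+|I|+\Omega|A|/4}\,d|w|\le C\kappa'\Omega .\tag{8}$$

A polymer incompatible with $p$ has an event in an excursion of $p$, or an excursion containing an event of $p$, or is event-free and winds on a cell where $p$ winds. By (8), such polymers have mass at most $C\kappa'(|p|+\Omega\ell(p))\le a(p)$, when weighted by $e^{a+|I|+\Omega|A|/4}$.

We now use Theorem 1 of [14]. It states that if $\int e^a d|w|<\infty$, and the $e^a|w|$-mass of the polymers incompatible with each $p$ is at most $a(p)$, then the cluster expansion converges absolutely. Moreover, the clusters containing a polymer from a set $E$ have absolute weight at most $\int_Ee^a\,d|w|$. We apply this to $e^{|I|+\Omega|A|/4}|w|$, noting that $|I|$ and $|A|$ are subadditive within a cluster. On the line, we apply it in finite time windows and take the monotone limit. ∎

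Only absolute values enter this proof. We may therefore *boost* packets by positive factors, as long as (7) remains true. A cluster whose total boost is large must then have a small actual weight.

### 3.3 The decimation step

At level $n$ each block is one generator. The cells are the copies of $W_{n+3}$, which we write as $M_0F_1M_1\cdots F_kM_k$. The $F_l$ are called *fast*.

Give each cell $k$ variables in $\mathbb F_q$. Let $Y_l(a)$ shift the $l$th variable, and let $U_l(a)$ multiply by $\chi(a\,\cdot)$ of that variable. Put $Y_0=Y_{k+1}=1$. Let $X'$ be generators obeying (2) on the collapsed chain, and set
$$\begin{aligned}X_{F_l}(a)&=U_l(a), & X_{M_l}(a)&=Y_l(a)Y_{l+1}(-a)\quad(l\ge1),\\ X_{M_0}(a)&=X'_B(a)\,Y_1(-a), & X_{\rm right}(a)&=X'_{\rm right}(a)\textstyle\prod_lU_l(-a).\end{aligned}\tag{9}$$
Here "right" is the right neighbor of the cell. All other generators are unchanged. These operators satisfy (2), and nontrivial monomials remain nontrivial, so traces are preserved.

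We resum the fast single events. The energy of a cell is then $\sum q\,r_{F_l}$, summed over its nonzero variables.

Within each excursion, move all factors $X'_B$ to the time of its first event. For a winding excursion, average over the choice of that event. The only slow operators that fail to commute with $X'_B$ come from the neighbors of $B$. These touch $B$, so any that are crossed belong to the same excursion. The move therefore changes the polymer weight only by a phase. We merge the moved factors into one $X'_B(c)$, and drop it if $c=0$.

An excursion has nonzero weight only if the shifts $Y_l$ cancel. Its total charges on $M_0,\dots,M_k$ must then all equal $c$. Hence:

**(P)** *Each new event on $B$ comes from at least $k+1$ old events on the $M_l$. Different new events come from disjoint sets of old events.*

On the line, the clusters with exactly one slow event define the new rates $r'$. Those with more slow events form $\mu'$.

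The construction commutes with the two symmetries imposed on $V$. The first multiplies charges by $c$ and $c^{-1}$ on alternate generators, so the $r'_i$ do not depend on the charge. The second makes them real.

**Lemma 2.** *Let the fast generators have nominal rate $\rho$, the $M_l$ have nominal rate $t_M$, and all non-fast nominal rates be at most $\rho'=u\rho$. Give $B$ any nominal rate within a factor $e^{\pm C_0}$ of $t_M^{k+1}/\rho^k$, where $C_0=k\ln q+k$. Consider a gas invariant under the first symmetry, with complex rates allowed, such that $|\ln(r_i/t_i)|\le\frac12$ and $\|\mu\|\le\eta$. Let $u$ and $\eta$ be smaller than a suitable constant.*

*(a) On the line, $\|\mu'\|\le Cu$ at the scale $\rho'$, and*
$$r'_B=\Big(\frac2q\Big)^k\frac{\prod_lr_{M_l}}{\prod_lr_{F_l}}\,e^{R_B},\qquad r'_i=r_i\,e^{R_i}\quad\text{outside the cells}.\tag{10}$$
*Here*
$$e^{R_j}=1+\sum_{I\ni j}R_{j,I},\qquad\sum_Ie^{|I|}|R_{j,I}|\le C(u+\eta).$$
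*Both $R_{j,I}$ and the part of $\mu'$ with label $I$ are analytic functions of the data lying over $I$.*

*(b) Let $(r,\mu^\Theta)$ be a gas on the circle with $\|\mu^\Theta\|\le\eta$, which agrees with $\mu$ on packets with $|A|<\Theta/2$. For large $\Theta$, its partition function is a scalar times that of a gas $(r',\mu'^\Theta)$. The new remainder has norm at most $Cu$ and agrees with $\mu'$ on such packets.*

*Proof.* Since $q\operatorname{Re}r_F\ge\rho$, we may take $\Omega=\rho$. Fix a large constant $G$. Boost each non-fast event by $\rho/(Gt_i)\ge1/(Gu)$, and boost each packet of $\mu$ by a further $1/(G\eta)$. By (6), condition (7) holds with $\kappa=C/G$. The boosted clusters at each position therefore have weighted intensity at most $C\rho$.

By (P), each new event at $j$ comes with a boost of at least $c\rho/t'_j$. Its weight in the new norm is $K\rho'/t'_j$, which is at most $Cu$ times this boost. Clusters with two or more slow events thus give
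$$\|\mu'\|\le C\rho\,(Cu)^2/\rho'\le Cu.$$

The smallest cluster giving one event on $B$ consists of $k+1$ single events of equal charge, one on each $M_l$, at times $\tau_l$. The $l$th cell variable is nonzero exactly between $\tau_{l-1}$ and $\tau_l$. The intensity is
$$\prod_lr_{M_l}\prod_{l=1}^k\int_{-\infty}^{\infty}e^{-q\,r_{F_l}|\tau|}\,d\tau ,$$
which is the leading factor in (10). Outside the cells, the smallest cluster is the single event itself, with intensity $r_i$. Every other contribution contains an extra non-fast event or a packet of $\mu$. Its extra boost gives the factor $C(u+\eta)$. Analyticity follows from uniform absolute convergence.

For (b), the clusters with $|A|<\Theta/2$ are the same on the circle and on the line. The one-event clusters on the circle therefore differ from the rates $r'$ only through clusters with $|A|\ge\Theta/2$. We put this difference into the remainder, with $A$ equal to the whole circle. Its norm is at most $Ce^{-\rho\Theta/8+\rho'\Theta/4}$, which tends to zero. ∎

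### 3.4 Magnetic moments

For even $N$, the operator $S_y=\chi(s_y)$ is the product of $X_i(1)$ over the bonds to the left of $y$. The trace $\Theta\operatorname{tr}(\sum_yS_y\,e^{-\Theta H})$ is the gas partition function with one additional *marked* packet, which contains one event $S_y$.

A *pure* mark has no other event, and we denote its intensity by $m_y$. Initially $m_y=1$ on the sites carrying a field, and $m_y=0$ on the two boundary sites. All other marked packets form a measure $\sigma$. Its norm is (6) without the prefactor $1/\rho$, with the product taken over ordinary events only.

If the fast generators are bonds, (9) gives $S_{M_l}=S'_B\,U_1(1)\cdots U_l(1)$. If they are sites, it gives $S_{F_l}=S'_{\rm right}\,Y_l(-1)$. All other $S_y$ are unchanged. In the excursion containing the mark, we collect the factors $X'_B$ at the time of the mark.

Property (P) needs checking only for a mark on $F_l$. The ordinary events of its excursion then have total charge $c$ on $M_0,\dots,M_{l-1}$, and $c+1$ on $M_l,\dots,M_k$.

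- If $c=0$, no event on $B$ is produced.
- If $c=-1$, we write $S'_{\rm right}X'_B(-1)=S'_{\rm left}$, and again no event on $B$ is produced.
- Otherwise all $k+1$ total charges are nonzero.

So (P) holds in each case.

Suppose that $|m_y|\le\bar m$ and $\|\sigma\|\le\eta\bar m$. Add the marked packets to the proof of Lemma 2, multiplied by $\rho/(G\bar m)$, with a further boost $1/\eta$ for $\sigma$. Keep the clusters with exactly one mark. For large $\Theta$, the same estimates give
$$m'_{y'}=\sum_{y\to y'}m_y+O\big((u+\eta)\bar m\big),\qquad\|\sigma'\|\le Cu\,\bar m .\tag{11}$$
The leading term comes from a pure mark alone. The moments of the $k+1$ sites joined by fast bonds add up, fast sites are discarded, and the other sites keep their moments.

## 4. The RG flow and the critical point

### 4.1 Control of the effective couplings

The actual rate of a block depends on its surroundings. As its nominal rate we use the rate it has in isolation. Thus $x_0=J_b$, $x_1=h$, $x_2=J_a$, and $x_N$ is the rate of the single generator left after steps $0,\dots,N-3$ on the chain $W_N$. Put
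$$\theta=-\ln h,\quad g_n=\ln\frac{x_n}{x_{n+1}},\quad\rho_n=\max(x_n,x_{n+1}),\quad u_n=\frac{\rho_{n+1}}{\rho_n},$$
$$\Gamma_n=\Gamma\zeta^n,\qquad\alpha=\frac1{100k^2},\qquad\varepsilon_n=e^{-\alpha\Gamma_{n-1}/2}.$$
Step $n$ is performed only if $g_n\ge\alpha\Gamma_n$. Let $\mathcal I_n$ be the set of $\theta$ with $J_a\le h\le J_b$ for which steps $0,\dots,n-1$ are performed.

Since $k\ge3$, we have $\zeta>1$. For any fixed $C$, the sum $\varepsilon_*=\sum_nC^{n+1}\varepsilon_n$ is therefore arbitrarily small when $\Gamma$ is large. We choose $v_0$ so that the initial remainder has norm at most $\varepsilon_0$.

**Lemma 3.** *For $\theta\in\mathcal I_n$, the level-$n$ gases of all the chains satisfy*
$$|\ln(r_i/t_i)|\le\tfrac1{10},\qquad\|\mu\|\le Cu_{n-1}\le\varepsilon_n\quad(n\ge1),\tag{12}$$
*where $t_i$ is the nominal rate. Moreover,*
$$g_{j+2}=kg_j-g_{j+1}+e_j,\qquad|e_j|\le C_0\quad(j<n),\tag{13}$$
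$$(-1)^n\,\partial_\theta g_n\asymp\lambda^n.\tag{14}$$

*Proof.* We use induction on $n$. Suppose step $n$ is performed. Then $g_n+g_{n+1}=kg_{n-1}+e_{n-1}\ge\alpha\Gamma_n$ if $n\ge1$, while $g_0+g_1=\Gamma$. Hence
$$u_n\le e^{-\alpha\Gamma_n}=\varepsilon_{n+1}^2.$$
Lemma 2 applies, and gives the next bound on $\|\mu\|$. Equation (10) for the isolated $W_{n+3}$ gives (13). It remains to control the rates.

Iterating (10), the rate of a copy of $W_N$ at level $N-2$ obeys
$$\ln r=\sum_i\pm\ln t_i^{\rm bare}+\text{const}+\sum_{m\le N-3}\sum_j\pm R_j^{(m)}.\tag{15}$$
Here $j$ runs over the level-$(m+1)$ generators of the block. The signs and the constant are the same for every copy. A bare coupling has the plus sign when it is of the same kind, bond or site, as the ends of the block.

Compare a copy inside a longer chain with the isolated block, whose data we denote by tildes. For an interval $I$ of level-$m$ generators in the block, put
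$$D_m(I)=\sup_{i\in I}|\ln r_i-\ln\tilde r_i|+\varepsilon_m^{-1}\big\|(\mu-\tilde\mu)\,\mathbf 1(\text{label}\subset I)\big\|\le3.$$
Set $D_m(I)=3$ if $I$ leaves the block. Inside the block, $D_0=0$.

Both sets of data lie well within the analyticity domain of Lemma 2 with $\eta=2\varepsilon_m$. Let $\hat I$ denote the interval lying over $I$. The Schwarz lemma gives
$$|R_j-\tilde R_j|\le C\varepsilon_m\sum_{l\ge1}e^{-l}D_m\big(\widehat{[j-l,j+l]}\big),$$
$$\big\|(\mu'-\tilde\mu')\,\mathbf 1(\text{label}\subset I)\big\|\le Cu_m\,D_m(\hat I).$$
Let $d(I)$ be the distance from $I$ to the exterior of the block. Since $d(\hat I)\ge d(I)$, induction on $m$ gives
$$D_m(I)\le C^{m+1}e^{-d(I)/2},\qquad|R_j^{(m)}-\tilde R^{(m)}_j|\le C^{m+1}\varepsilon_m\,e^{-d(j)/2}.$$
Summing in (15), we find $|\ln(r/x_N)|\le C\varepsilon_*$. The copy undergoes at most two more steps before it is absorbed into a larger block, and these add $O(\varepsilon_*)$. This proves (12).

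Next put $D_m=\sup_i|\partial_\theta\ln r_i|+\|\partial_\theta\mu\|/\varepsilon_m$, so that $D_0\le1$. Cauchy estimates in the same domain give $|\partial_\theta R^{(m)}_j|\le C\varepsilon_mD_m$ and $D_{m+1}\le CD_m$. Each level contributes at most $|W_N|$ terms to (15). Hence
$$\partial_\theta\ln x_N=(-1)^Nf_N+O(\varepsilon_*|W_N|),$$
where $f_N$ is the number of sites in $W_N$. Since $f_n+f_{n+1}=(|W_n|+|W_{n+1}|)/2$, (14) follows. ∎

### 4.2 The critical field and the crossover length

By (13), the combination $b_n=g_{n+1}+\lambda g_n$ satisfies $b_{n+1}=\zeta b_n+e_n$. Also $\Gamma\le b_0\le\lambda\Gamma$. For large $\Gamma$ we therefore have
$$\Gamma_n/2\le g_{n+1}+\lambda g_n\le2\lambda\Gamma_n\qquad\text{on }\mathcal I_n.\tag{16}$$
Together with (13), this gives $|g_j|\le C\Gamma_j$ for $j\le n+1$.

We claim that, for $n\ge2$, the set $\mathcal I_n$ is a closed interval with $g_{n-1}=\alpha\Gamma_{n-1}$ at one end and $g_{n-2}=\alpha\Gamma_{n-2}$ at the other. This is immediate for $n=2$. Assume it for $n$. At the first end, (16) gives
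$$g_n\ge(\tfrac12-\lambda\alpha)\Gamma_{n-1}>\alpha\Gamma_n.$$
At the second end, (13) and (16) give
$$g_n\le\big(k\alpha-\tfrac12+\lambda\alpha\big)\Gamma_{n-2}+C_0<0.$$
Since $g_n$ is monotone by (14), the claim holds for $n+1$.

By (14), $|\mathcal I_n|\le C\Gamma(\zeta/\lambda)^n$. The nested intervals thus shrink to a single point $\theta_c=-\ln h_c$. At this point $g_{n+2}\ge0$ for every $n$. Equations (13) and (16) then give $(k+\lambda)g_n\ge\Gamma_n/2-C_0$, so that $g_n(\theta_c)\ge2\alpha\Gamma_n$.

For $\delta=\theta-\theta_c\ne0$, let $n_\delta$ be the first step that is not performed. At $n=n_\delta$, the point $\theta$ lies in $\mathcal I_n$, and $g_n(\theta)\le g_n(\theta_c)-\alpha\Gamma_n$. Using (14) and the bound on $|\mathcal I_n|$, we obtain
$$|\delta|\asymp(\zeta/\lambda)^{n_\delta},\qquad(-1)^{n_\delta}\delta<0.$$
Consequently
$$\lambda^{n_\delta}\asymp|\delta|^{-\ln\lambda/\ln(\lambda/\zeta)}=\xi .\tag{17}$$

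## 5. The critical point and its neighborhood

### 5.1 The last step

We stop the flow at level $n=\min(n_\delta,N)$, with $n_\delta=\infty$ at $\delta=0$. By (17), $\lambda^n\asymp\min(L,\xi)$. The sign condition in the theorem makes a finite $n_\delta$ differ from $N$ in parity. Write $\rho=\rho_n$.

We now eliminate all remaining variables at once.

- If $n<N$, the *separators* are the generators $W_{n+2}$. The cells are the runs between them, each equal to $W_{n+1}$ or to $(W_{n+1}W_n)^kW_{n+1}$.
- If $n=N$, the separator is $W_{N+1}$, and the cells are the two generators $W_N$.

In both cases the cells begin and end at odd positions. The basis (5) therefore factorizes over cells, and no slow operators remain. We resum all single events inside the cells.

Each $H_B$ is irreducible and has nonpositive off-diagonal elements. Its ground state $\psi=|0\rangle$ is thus unique and positive. In particular, it is invariant under simultaneous shifts of all the $n_i$ in $B$.

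Let $t$ be the nominal rate of the odd generators. The eigenvalue equation bounds the ratio of $\psi$ at neighboring configurations by $C\rho/t$. Hence $\psi_{\max}/\psi_{\min}\le(C\rho/t)^{k+1}$. For any function $f$,
$$\langle f\psi,H_Bf\psi\rangle\ge ct\,\psi_{\min}^2\sum_{\text{neighbors}}|f-f'|^2\ge ct\Big(\frac{\psi_{\min}}{\psi_{\max}}\Big)^2\operatorname{Var}_{\psi^2}f.$$
We may therefore take $\Omega=c\rho\,(t/\rho)^{2k+3}\le\rho$. Condition (7) holds with
$$\kappa=C\,(t_{\rm sep}+\rho\,u_{n-1})/\Omega .$$

We need the stronger statement that
$$\kappa\rho/\Omega\ \text{ is arbitrarily small for large }\Gamma.\tag{18}$$
If $n=N$, or if $g_n\le0$, then $t=\rho$. The ratio $t_{\rm sep}/\rho$ is at most $e^{-\alpha\Gamma_n}$ in the first case and $e^{-\Gamma_n/2}$ in the second, so (18) holds.

Otherwise $0<g_n<\alpha\Gamma_n$. Then (16) gives $g_{n+1}\ge\Gamma_n/4$ and $g_{n-1}\ge\Gamma_n/(4k)$. Since $u_{n-1}=e^{-g_{n-1}}$ in this case,
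$$\kappa\rho/\Omega\le C\exp\Big[(4k+6)\alpha\Gamma_n-\frac{\Gamma_n}{4k}\Big]\le Ce^{-\Gamma_n/(8k)} .$$
This proves (18).

### 5.2 The energy gap

*Lower bound.* The logarithm of $\operatorname{Tr}e^{-\Theta H}$ is the sum of the subtracted cell constants and the scalar clusters of all the steps. The dimension factors cancel the normalization of $\operatorname{tr}$.

Clusters with $|A|<\Theta/2$ agree with those on the line. The others are suppressed by the arc weight in Lemma 1, and every step has an energy scale at least $\Omega$. At fixed $L$, therefore,
$$\ln\operatorname{Tr}e^{-\Theta H}=-\Theta E+O(\Theta e^{-\Omega\Theta/8}),$$
where $E$ is given by the intensities on the line. It follows that $E$ is a simple ground-state energy, and that $\Delta\ge\Omega/8$.

*Upper bound.* Add a generator $X_0(a)=\chi(an_1)$ with a very small bare and nominal rate $z$. It obeys (2), and its events are never eliminated before the last step. The other rates are therefore unchanged, and a packet with $j$ events on it is proportional to $z^j$. By (10), its own rate at level $n$ is $r_0=z(1+O(\varepsilon_*))$.

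Consider the term of order $z^2$ in $-E(z)$. It comes from the clusters of the last step. The state $X_0(a)|0\rangle$ transforms nontrivially under the simultaneous shifts, so it is orthogonal to $|0\rangle$. Two single events on generator $0$ thus contribute
$$r_0^2\sum_{a\ne0}\int_0^\infty\langle0|X_0(-a)e^{-\tau H_B}X_0(a)|0\rangle\,d\tau\ \ge\ cz^2/\rho ,$$
where we used $\|H_B\|\le C\rho$.

To bound the other clusters, boost each event on generator $0$ by $\Omega/(Gz)$. Boost every packet other than the single events on generator $0$ by $1/(G\kappa)$. Lemma 1 bounds the other contributions of order $z^2$ by $C\kappa z^2/\Omega$. By (18), the full coefficient of $z^2$ is at least $c/\rho$.

On the other hand, $H$ commutes with the simultaneous shift of all the $n_i$. Its unique ground state therefore has $\langle X_0(a)\rangle=0$. Second-order perturbation theory bounds the same coefficient by $(q-1)^2/\Delta$. We conclude that
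$$\Omega/8\le\Delta\le C\rho_n .$$

Finally, $\rho_n\le J_be^{-\alpha\Gamma_{n-1}}$, while $|g_j|\le C\Gamma_j$ gives $\Omega\ge J_be^{-C\Gamma_n}$. Hence
$$-\ln(\Delta/J_b)\asymp\zeta^n=(\lambda^n)^\omega,$$
which is part (i) of the theorem.

### 5.3 The magnetization

Let $N$ be even, and put $\bar m_n=(k+1)^{\lceil n/2\rceil}$. Sites merge at the even steps. By induction from (11), a site of type $W_{2j+1}$ at level $n$ has
$$m_y=(k+1)^j+O(\varepsilon_*\bar m_n).$$
The boundary sites have $m_y=O(\varepsilon_*\bar m_n)$, and $\|\sigma\|\le Cu_{n-1}\bar m_n$. In particular, the separators are sites with $m_y=\bar m_n(1+O(\varepsilon_*))$.

In the last step, $S_y$ is a product of two factors. One acts on the cell containing $y$, if there is such a cell, and we treat it as an ordinary event. The other is the product of the simultaneous shifts $T_B=\prod_{i\in B,\ i\text{ odd}}X_i(1)$ over the cells entirely to the left of $y$.

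Each $T_B$ is unitary, commutes with $H_B$ and fixes $|0\rangle$. Inserting it at the time $\tau_0$ of the mark affects only the excursion present at that time, and preserves all bounds.

Fix the marked polymer $p_0$. The weight of another polymer $p$ is modified only in three cases:

- $p$ is incompatible with $p_0$;
- $A(p)$ is the whole circle;
- $(y,\tau_0)\in I(p)\times A(p)$.

To see this, suppose that $p$ lies to the left of $y$ and that $A(p)$ is a proper arc containing $\tau_0$. Commute the $T_B$ back to the start of the arc. By (5), each separator event gives opposite phases on its two adjacent cells, so the total phase is one. If $p$ lies to the right of $y$, or if $\tau_0\notin A(p)$, nothing is inserted in it.

By (8), the $e^a|w|$-mass of the modified polymers is at most $C\kappa\,a(p_0)+o(1)$ as $\Theta\to\infty$. By the theorem of [14], the ratio of the modified and unmodified partition functions is $\exp[O(\kappa\,a(p_0))+o(1)]$. In the limit, it differs from one by at most $C\kappa e^{2a(p_0)}$.

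A pure mark alone contributes $m_y\langle S_y\rangle_0$, where the expectation is in the product of the cell ground states. Every other marked polymer contains an unmarked packet or a packet of $\sigma$, or else winds. Boost those packets by $1/(G\kappa)$ and apply (8). The total $e^{2a}$-weighted intensity of these polymers is then at most $C\kappa\bar m_n$ per position. Letting $\Theta\to\infty$ gives
$$\sum_y\langle S_y\rangle=\sum_ym_y\langle S_y\rangle_0+O(\kappa\,\bar m_nL_n).$$
The left side refers to the original chain. The right side refers to the level-$n$ chain, which has $L_n\asymp L/\lambda^n$ generators.

In the basis (5), $S_y$ is a permutation matrix and the cell ground states are positive. Hence $0\le\langle S_y\rangle_0\le1$, with equality to one on the separators. The separators make up a fixed positive fraction of the generators. Since $\kappa$ and $\varepsilon_*$ are small,
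$$\mathcal M\asymp\frac{(k+1)^{n/2}}{\lambda^n}=(\lambda^n)^{-\beta/\nu}.$$
This is part (ii), and the proof of the theorem is complete. ∎

## 6. Discussion and conclusions

We have shown that the exponents (1) are exact for strongly modulated Potts chains, and that they are stable under weak interactions of either sign. Three consequences follow directly from the theorem.

- At $h=h_c$, the gap obeys $-\ln(\Delta/J_b)\asymp L^\omega$, and the magnetization obeys $\mathcal M\asymp L^{-\beta/\nu}$.
- For $h$ slightly below $h_c$, the magnetization as $L\to\infty$ lies between two constant multiples of $\delta^\beta$. It vanishes continuously even for $q\ge5$, where the uniform Potts chain has a first-order transition.
- On both sides of $h_c$, the gap stays open as $L\to\infty$, with $-\ln(\Delta/J_b)\asymp|\delta|^{-\omega\nu}$. There is thus no Griffiths phase near the transition. For $h>h_c$, the gap also implies exponential decay of the spin correlations [17].

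For $k=3$, the exponents are $\omega\simeq0.317$, $\nu\simeq1.464$ and $\beta\simeq0.247$.

The proof also explains the universality. The number of states and the interaction enter the flow (13) only through bounded terms. These shift the critical field, while the logarithms of the coupling ratios grow as $\zeta^n$. The errors of the decimation rule decrease doubly exponentially with the number of steps, and they depend only weakly on distant couplings.

The result has some limits. The modulation must be strong, and we have not computed the threshold. The restriction to prime powers ensures that a symmetry makes the effective rates independent of the charge. As in [6], $\xi$ is the crossover length at which the flow stops and finite-size scaling saturates. We have not treated the marginal case $k=2$, the Rudin-Shapiro sequences, or the critical pair correlations considered in [6]. Whether arbitrarily weak modulation leads an interacting chain to the same fixed point remains open.
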